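\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{DEF}{Definition}[section]
\theoremstyle{plain}
\newtheorem{THM}[DEF]{Theorem}
\newtheorem{COR}[DEF]{Corollary}
\newtheorem{LEM}[DEF]{Lemma}
\newtheorem{PRP}[DEF]{Proposition}
\theoremstyle{remark}
\newtheorem{REM}[DEF]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Cast}{\ensuremath{\mathrm{C}^*}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}[1]{\emph{Ad #1:}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dft}{def}

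\begin{document}
\title{Quasidiagonality and compact open subsets\\ of primitive ideal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The question of Blackadar and Kirchberg, whether stably finite nuclear
\Cast-algebras are quasidiagonal, is answered affirmatively for all separable
algebras whose ideals satisfy the universal coefficient theorem (UCT). Neither
simplicity nor a faithful trace is assumed. We show that the only obstruction
to quasidiagonality is an index obstruction carried by the quasi-compact open
subsets of the primitive ideal space, and the UCT is needed only for the algebra
and the ideals belonging to these subsets. It follows that stable finiteness
and quasidiagonality coincide for separable type~I algebras. The same holds for
crossed products of separable commutative \Cast-algebras by countable amenable
groups. Moreover, a positive solution of the UCT problem would settle the
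question of Blackadar and Kirchberg completely.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The (closed two-sided) ideals of a separable \Cast-algebra $A$ correspond to the
open subsets of its primitive ideal space $\Prim(A)$, a second countable,
locally quasi-compact $\mathrm{T}_0$-space. Harnisch and Kirchberg
\cite[thm.~1.4, cor.~1.5]{HK} have determined which spaces occur for nuclear
$A$. Their models are strongly purely infinite crossed products $E\rtimes\Z$,
where $E$ is an inductive limit of type~I algebras. We study here how the
primitive ideal space governs \emph{finiteness}. The main problem in this
direction concerns the following two properties. We write $\widetilde A$ for
$A$ with a unit adjoined, and c.p.c.\ for completely positive and contractive.

\begin{DEF}
A separable \Cast-algebra $A$ is
\begin{enumerate}
\item \emph{stably finite} if every isometry in $M_n(\widetilde A)$ is unitary,
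for every $n$,
\item \emph{quasidiagonal} if there are c.p.c.\ maps
$\varphi_k\colon A\to M_{n_k}$ with
$\|\varphi_k(ab)-\varphi_k(a)\varphi_k(b)\|\to0$ and $\|\varphi_k(a)\|\to\|a\|$
for all $a,b\in A$ (cf.~\cite{Voi91}).
\end{enumerate}
\end{DEF}

Quasidiagonal algebras are stably finite. Blackadar and Kirchberg \cite{BK}
asked whether the converse holds for nuclear algebras; see also \cite{STW}.

Two extreme cases are understood. Tikuisis, White and Winter \cite{TWW} proved
that a separable nuclear algebra is quasidiagonal if it satisfies the UCT and
has a \emph{faithful} tracial state. Gabe \cite{Gabe} proved that a separable
exact \emph{traceless} algebra is quasidiagonal if and only if it is stably
finite, and that this happens exactly if $\Prim(A)$ has no non-empty
quasi-compact open subset. Between these extremes there are results for special
classes. They cover $C(X)\rtimes\Z$ \cite{Pim}, crossed products of AF algebras
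by $\Z$ \cite{Br}, type~I algebras all of whose quotients are stably finite
\cite{Sp}, and certain extensions of quasidiagonal algebras \cite{BD,Mou}.
To our knowledge the general question has remained open even if the UCT is
granted for all nuclear algebras.

The difficulty is that stable finiteness does not pass to quotients, so that
one cannot argue along a composition series. In addition, traces may live on
infinitely many levels of the ideal lattice, with traceless pieces in between.
We need two more notions. By a \emph{trace} we always mean a densely finite,
lower semi-continuous trace. A trace $\tau$ on $I$ induces a homomorphism
$\tau_*\colon K_0(I)\to\R$.

\begin{DEF}\label{D:compact}
Let $I$ be an ideal of a separable \Cast-algebra $A$.
\begin{enumerate}
\item $I$ is \emph{compact} if $\Prim(I)$ is quasi-compact. Equivalently, every
increasing sequence of ideals with union dense in $I$ is eventually equal to
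$I$. The zero ideal is compact.
\item A trace $\tau$ on $I$ is \emph{balanced in $A$} if $\tau_*$ vanishes on
the kernel of $K_0(I)\to K_0(A)$, that is, on the image of the index map
$\partial\colon K_1(A/I)\to K_0(I)$.
\end{enumerate}
\end{DEF}

For example, let $S$ be the unilateral shift. The trace on the compact operators
$\K$ is not balanced in $\Cast(S)$. The sum of the two traces on $\K\oplus\K$
is balanced in $\Cast(S\oplus S^*)+(\K\oplus\K)$.

Our main result is the following.

\begin{THM}\label{T:main}
Suppose that $A$ is a separable nuclear \Cast-algebra and that $A/I$ satisfies
the UCT for every compact ideal $I$ of $A$ (including $I=0$). Then the following
are equivalent:
\begin{enumerate}
\item $A$ is quasidiagonal.
\item $A$ is stably finite.
\item Every non-zero compact ideal of $A$ has a non-zero trace that is balanced
in $A$.
\end{enumerate}
\end{THM}

By the two-out-of-three property of the UCT class, the hypothesis says that $A$
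and its compact ideals satisfy the UCT.

\begin{COR}\label{C:main}
\mbox{}
\begin{enumerate}
\item A separable \Cast-algebra of type~I, or an inductive limit of a sequence
of such algebras, is quasidiagonal if and only if it is stably finite.
\item If all separable nuclear \Cast-algebras satisfy the UCT, then all
separable nuclear stably finite \Cast-algebras are quasidiagonal.
\end{enumerate}
\end{COR}

For crossed products it suffices to look at the invariant ideals of the
coefficient algebra. No freeness, minimality or invariant measure is assumed.

\begin{THM}\label{T:crossed}
Let a countable amenable group $\Gamma$ act on a separable nuclear
\Cast-algebra $B$. Suppose that $(B/L)\rtimes\Gamma$ satisfies the UCT for every
invariant ideal $L$ of $B$. Then $B\rtimes\Gamma$ is quasidiagonal if and only
if it is stably finite. The hypothesis holds
\begin{enumerate}
\item if $B$ is commutative, and
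\item if $\Gamma=\Z^d$ and $B$ is an inductive limit of a sequence of type~I
algebras.
\end{enumerate}
\end{THM}

Case (ii) contains all crossed products $E\rtimes\Z$ of the kind used in
\cite{HK}.

\medskip

We outline the proof. Let $R$ be the hyperfinite $\mathrm{II}_1$ factor. To a
finite set $F\subset A$ and $\eps>0$ we attach an ideal $I_{F,\eps}$. It is the
part of $A$ that cannot be reached by maps into $\K\otimes R$ which are
multiplicative on $F$ up to $\eps$ in operator norm. The point is that such maps
can be enlarged in two ways \emph{without increasing $\eps$}. The first way
shows that $I_{F,\eps}$ is compact (Section~\ref{S:ideal}). The second shows
that it has no non-zero balanced trace (Section~\ref{S:traces}). Hence it is
zero if $A$ is stably finite. In Section~\ref{S:matrices} we pass from $R$ to
matrices. This creates new errors, but we can make their rank small compared
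with all levels of the ideal lattice at once. A single extension then removes
them.

Several ideas are taken from earlier work. Patching maps along a quasi-central
approximate unit goes back to Voiculescu's proof of homotopy invariance
\cite{Voi91}. The importance of compact ideals was recognized by Gabe
\cite{Gabe}. The use of the index map and of absorbing extensions follows
Spielberg \cite{Sp} and Brown and Dadarlat \cite{BD}. Section~\ref{S:matrices}
adapts Schafhauser's proof \cite{Sch} of the theorem of \cite{TWW}.

We do not remove the UCT hypothesis, and we do not prove AF-embeddability
(cf.\ Section~\ref{S:UCT}). The known results that we use are stated in the
Appendix.

\section{Ideals attached to almost multiplicative maps}\label{S:ideal}

In this section $A$ is a separable nuclear \Cast-algebra, $F=F^*$ is a finite
set of contractions in $A$, and $\eps>0$. For a c.p.c.\ map $\varphi$ on $A$ put
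\[
\Delta_\varphi(a):=\varphi(a^*a)-\varphi(a)^*\varphi(a)\ge0,
\qquad
\dft(\varphi):=\max_{a\in F}\|\Delta_\varphi(a)\|.
\]

\subsection{Strict limits of maps into $\K\otimes R$}

For a unital \Cast-algebra $B$ let $\cH_B$ be the standard Hilbert $B$-module,
with orthonormal basis $e_1,e_2,\ldots$. Its adjointable operators
$\cL(\cH_B)$ are the multipliers of $\K(\cH_B)=\K\otimes B$. A sequence of
c.p.c.\ maps $\varphi_k\colon A\to\cL(\cH_B)$ \emph{converges strictly} to
$\varphi$ if $\varphi_k(a)\to\varphi(a)$ strictly for each $a\in A$. This means
that $\varphi_k(a)e_j\to\varphi(a)e_j$ for all $a$ and $j$. Since $A$ is
separable, this convergence comes from a metric.

A \emph{representation} is a possibly degenerate $*$-representation $\sigma$ on
a separable infinite-dimensional Hilbert space $H\cong\ell_2$. We let it act on
$\cH_B$ as $\sigma\otimes1$.

\begin{DEF}
Let $\cC=\cC(F,\eps)$ be the set of strict limits
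$\Psi\colon A\to\cL(\cH_R)$ of sequences of c.p.c.\ maps
\[
\varphi_k\colon A\to\K\otimes R
\qquad\text{with}\qquad \limsup_k\dft(\varphi_k)\le\eps .
\]
Let $I_{F,\eps}$ be the intersection of the kernels of all $*$-homomorphisms
in~$\cC$.
\end{DEF}

The set $\cC$ contains $0$ and is invariant under unitary conjugation. So
membership in $\cC$ makes sense for maps acting on any Hilbert module isomorphic
to $\cH_R$. The aim of this section is the following proposition.

\begin{PRP}\label{P:ideal}
\mbox{}
\begin{enumerate}
\item Every representation of $A$ that vanishes on $I_{F,\eps}$ belongs to $\cC$.
\item The ideal $I_{F,\eps}$ is compact.
\end{enumerate}
\end{PRP}

\begin{LEM}\label{L:perm}
\mbox{}
\begin{enumerate}
\item $\cC$ is closed under strict limits and countable direct sums.
\item If $\Psi_1,\Psi_2\colon A\to\cL(\cH_R)$ are c.p.c.\ and
$\Psi_1\oplus\Psi_2\in\cC$, then $\Psi_1\in\cC$.
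\item $I_{F,\eps}$ is the kernel of a single $*$-homomorphism in $\cC$.
\end{enumerate}
\end{LEM}

\begin{proof}
\Ad{(i)} Strict limits are handled by a diagonal argument, and finite sums are
obvious. A countable sum is the strict limit of its finite partial sums.

\Ad{(ii)} Choose unitaries $U_k\colon\ell_2\oplus\ell_2\to\ell_2$ with
$U_k(e_j,0)=e_j$ for $j\le k$. Then $U_k(\Psi_1\oplus\Psi_2)U_k^*$ converges
strictly to $\Psi_1$.

\Ad{(iii)} The norm of $a+I_{F,\eps}$ is the supremum of $\|\pi(a)\|$ over the
$*$-homomorphisms $\pi\in\cC$. By separability countably many $\pi$ suffice for
all $a$. Take their direct sum.
\end{proof}

The next lemma is the reason why errors do not accumulate. The old error can be
pushed to infinity, and the new one is compact. So one gets their maximum and
not their sum.

\begin{LEM}\label{L:glue}
Let $\pi\in\cC$ be a $*$-homomorphism. Let $\Psi\colon A\to\cL(\cH_R)$ be a
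c.p.c.\ map with $\dft(\Psi)\le\eps$ and $\Psi(a)-\pi(a)\in\K\otimes R$ for all
$a\in A$. Then $\Psi\in\cC$.
\end{LEM}

\begin{proof}
Put $c:=\Psi-\pi$, and let $\varphi_k\to\pi$ be as in the definition of $\cC$.
Take an approximate unit $(h_j)$ of $\K\otimes R$ that is quasi-central for
$\pi(A)$. Put $x_j:=h_j^{1/2}$ and $y_j:=(1-h_j)^{1/2}$. Then
\[
\varphi_{j,k}(a):=x_j\Psi(a)x_j+y_j\varphi_k(a)y_j
\]
defines a c.p.c.\ map into $\K\otimes R$. Since $1-y_j\in\K\otimes R$ and
$\varphi_k\to\pi$ strictly, we have in norm
\[
\lim_k\bigl(\varphi_{j,k}(a)-\varphi_k(a)\bigr)
=x_j\Psi(a)x_j+y_j\pi(a)y_j-\pi(a).
\]
As $j\to\infty$ the right side tends to $c(a)$ in norm. By separability there
are $k_j\to\infty$ such that $\psi_j:=\varphi_{j,k_j}$ satisfies
\begin{equation}\label{E:glue}
\|\psi_j(a)-\varphi_{k_j}(a)-c(a)\|\to0\qquad(a\in A).
\end{equation}
In particular $\psi_j\to\Psi$ strictly.

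Because $c(a)$ is compact, $\varphi_{k_j}(a)^*c(a)\to\pi(a)^*c(a)$ in norm.
Thus \eqref{E:glue} shows that $\Delta_{\psi_j}(a)-\Delta_{\varphi_{k_j}}(a)$
converges in norm to
\[
c(a^*a)-\pi(a)^*c(a)-c(a)^*\pi(a)-c(a)^*c(a)=\Delta_\Psi(a).
\]
This element is compact. On the other hand
$\Delta_{\varphi_{k_j}}(a)\to\Delta_\pi(a)=0$ strictly. Hence
$\|\Delta_{\varphi_{k_j}}(a)\Delta_\Psi(a)\|\to0$. For positive elements $s,t$
one has $\|s+t\|\le\max(\|s\|,\|t\|)+\|st\|^{1/2}$. It follows that
$\limsup_j\dft(\psi_j)\le\eps$.
\end{proof}

\subsection{Representations and compactness}

\begin{proof}[Proof of Proposition \ref{P:ideal}]
Write $I:=I_{F,\eps}$ and $C:=A/I$.

\Ad{(i)} Let $\pi\in\cC$ be a $*$-homomorphism with kernel $I$, and regard it as
a faithful map on $C$. Let $\omega$ be a pure state of $C$, let $G\subset C$ be
finite, and let $\eta>0$. We first find $m$ and $w\in\cH_R^{\oplus m}$ with
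\begin{equation}\label{E:vector}
\|\langle w,\pi^{\oplus m}(a)w\rangle-\omega(a)1\|\le2\eta\qquad(a\in G).
\end{equation}
By excision (Remark~\ref{R:maps}(iv)) there is $h\in C_+$ of norm one with
$\|hah-\omega(a)h^2\|<\eta$ for $a\in G$. Choose $\xi\in\cH_R$ with
$\|\xi\|\le1$ such that $t:=\langle\xi,\pi(h^2)\xi\rangle\in R$ has norm greater
than $1/2$. Let $f\ne0$ be the spectral projection of $t$ for $(1/2,\infty)$,
and put $r:=t^{-1/2}f$. Then $r^*tr=f$ and $\|r\|^2\le2$. Since $R$ is a finite
factor, there are $v_1,\ldots,v_m\in fR$ with $\sum v_i^*v_i=1$. The vector
$w:=(\pi(h)\xi rv_i)_{i\le m}$ satisfies \eqref{E:vector}, because the
difference there equals
\[
\sum_i v_i^*r^*\bigl\langle\xi,\pi(hah-\omega(a)h^2)\xi\bigr\rangle rv_i .
\]

Let $\xi_1,\ldots,\xi_n$ be orthonormal vectors in the GNS representation
$\sigma_\omega$. By Kadison's transitivity theorem they are the images of the
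cyclic vector under elements $b_1,\ldots,b_n\in C$. Apply \eqref{E:vector} to
the elements $b_i^*b_j$ and $b_i^*ab_j$, and put $w_j:=\pi^{\oplus m}(b_j)w$.
The Gram matrix of the $w_j$ is close to $1\in M_n(R)$. After multiplying by its
inverse square root we may assume $\langle w_i,w_j\rangle=\delta_{ij}1$. We can
thus make $\langle w_i,\pi^{\oplus m}(a)w_j\rangle$ as close as we like to
$\langle\xi_i,\sigma_\omega(a)\xi_j\rangle1$ for finitely many given $a$.

Now let $\sigma$ be an ample representation of $C$ (Remark~\ref{R:maps}(iii))
that is a direct sum of irreducible representations and of a zero
representation. Choose its basis $(e_j)$ adapted to this decomposition, and fix
$n$. Use separate copies of $\pi$, or of $0$, for the different summands. This
gives a finite direct sum $\pi'$ of copies of $\pi$ and $0$, and orthonormal
vectors $w_1,\ldots,w_n$, whose matrix coefficients approximate those of
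$e_1,\ldots,e_n$ on a given finite set. Add one more zero summand to $\pi'$.
Then the complement of the $w_j$ is isomorphic to $\cH_R$ by Kasparov's
stabilization theorem. So there is a unitary onto $\cH_R$ that sends $w_j$ to
$e_j$ for $j\le n$. In this way we obtain $*$-homomorphisms $\pi_k\in\cC$ with
\[
\langle e_i,\pi_k(a)e_j\rangle\to\langle e_i,\sigma(a)e_j\rangle1
\qquad\text{for all } i,j,a .
\]
Expand the inner product of $(\pi_k(a)-\sigma(a))e_j$ with itself, and use that
$\pi_k$ and $\sigma$ are multiplicative. This shows that $\pi_k\to\sigma$
strictly. Hence $\sigma\in\cC$.

If $\rho$ is any representation of $C$, then $\rho\oplus\sigma$ is a point-norm
limit of unitary conjugates of $\sigma$ by Voiculescu's theorem. So
$\rho\in\cC$ by Lemma~\ref{L:perm}.

\smallskip
\Ad{(ii)} Let $I_1\subset I_2\subset\cdots$ be ideals with union dense in $I$.
Let $q\colon A\to C$ be the quotient map, and let $s\colon C\to A$ be a c.p.c.\
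right inverse of $q$ (Remark~\ref{R:maps}(ii)). Fix $\delta>0$ with
$27\delta<\eps$. Since $b-sq(b)\in I$ for all $b\in A$, there is $j$ with
\[
\|(b-sq(b))+I_j\|\le\delta\qquad\text{for } b\in F\cup\{a^*a: a\in F\}.
\]
Let $\pi$ be a representation of $A$ on $H$ with kernel $I_j$. We show that
$\pi\in\cC$. This gives $I\subset I_j$, as required.

The c.p.c.\ map $\rho:=\pi sq$ factors through $C$. By Stinespring's theorem it
is the compression to $H$ of a representation $\sigma$ on $H\oplus H'$ that
vanishes on $I$. We may take $H'$ infinite-dimensional. By (i), $\sigma\in\cC$.
Let $P$ be the projection onto $H$, and extend $\pi$ by zero on $H'$. For
$a\in F$,
\[
\|(\sigma(a)-\pi(a))P\|^2
=\|\rho(a^*a)-\rho(a)^*\pi(a)-\pi(a)^*\rho(a)+\pi(a^*a)\|\le3\delta .
\]
Put $\gamma:=\sqrt{3\delta}$. Since $F=F^*$, also
$\|P(\sigma(a)-\pi(a))\|\le\gamma$.

Let $(h_n)$ be an approximate unit of $\K(H)$ that is quasi-central for
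$\pi(A)$. On $H\oplus H'$ put $x_n:=h_n^{1/2}$, $y_n:=(1-h_n)^{1/2}$ and
\[
\Psi_n(a):=x_n\pi(a)x_n+y_n\sigma(a)y_n .
\]
Then $\Psi_n-\sigma$ has compact values. Moreover
$\Psi_n=W^*(\pi\oplus\sigma)W$ for the isometry $W:=\binom{x_n}{y_n}$. For
$a\in F$ and $T:=\pi(a)\oplus\sigma(a)$ we get
\begin{align*}
\|\Delta_{\Psi_n}(a)\|^{1/2}
&=\|(1-WW^*)TW\|\le\|TW-W\sigma(a)\|\\
&\le\|\pi(a)x_n-x_n\sigma(a)\|+\|[\sigma(a),1-y_n]\|\le3\gamma+o(1).
\end{align*}
The last step uses that $x_n$ and $1-y_n$ are supported on $H$ and
asymptotically commute with $\pi(a)$. As $9\gamma^2<\eps$, Lemma~\ref{L:glue}
gives $\Psi_n\in\cC$ for large $n$. The maps $\Psi_n$ converge strictly to the
direct sum of $\pi$ and the compression of $\sigma$ to $H'$. So $\pi\in\cC$ by
Lemma~\ref{L:perm}.
\end{proof}

\section{Traces on compact ideals}\label{S:traces}

We prove two propositions, in which $A$ is again separable and nuclear.

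\begin{PRP}\label{P:exist}
If $A$ is stably finite, then every non-zero compact ideal of $A$ has a non-zero
trace that is balanced in $A$.
\end{PRP}

\begin{PRP}\label{P:none}
If $A/I_{F,\eps}$ satisfies the UCT, then $I_{F,\eps}$ has no non-zero trace
that is balanced in $A$.
\end{PRP}

If $I\neq0$ is compact and $a\in I$ is a strictly positive contraction, then the
ideals generated by the elements $(a-t)_+$ increase to $I$ as $t\to0$. So there
is $\delta\in(0,1)$ such that
\begin{equation}\label{E:full}
a_0:=(a-\delta)_+\quad\text{is full in } I .
\end{equation}
We write $[b]$ for the class of a positive element in the Cuntz semigroup, and
regard $\Cu(I)$ as a subsemigroup of $\Cu(\widetilde A)$.

\begin{proof}[Proof of Proposition \ref{P:exist}]
Let $a,\delta,a_0$ be as in \eqref{E:full}, and put $x:=[a_0]$. Let $W$ be the
set of $y\in\Cu(I)$ with $y\le nx$ for some $n$. By fullness, $W$ contains
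$[(b-t)_+]$ for all $b\in(I\otimes\K)_+$ and $t>0$. Define a translation
invariant preorder on $W$ by
\[
y\preceq z\quad:\Longleftrightarrow\quad
y+m[1]\le z+m[1]\ \text{ in }\Cu(\widetilde A)\text{ for some } m\ge0 .
\]

\emph{There is no $w\in W$ with $x+w\preceq w$.}
Suppose that there is one, and let $w\le nx$. Iteration gives
$jx\preceq jx+w\preceq w\preceq nx$ for all $j$. The element
$x':=[(a-\delta/2)_+]$ lies in $W$. So $nx'+x\preceq nx$, that is,
\[
nx'+m[1]+x\le nx+m[1]\qquad\text{for some } m .
\]
Put $k:=n+m$, $c:=a^{\oplus n}\oplus1_m\in M_k(\widetilde A)$ and
$z:=[(\delta-c)_+]$. Then $[(c-\delta)_+]=nx+m[1]$ and
$[(c-\delta/2)_+]=nx'+m[1]$. The elements $(c-\delta)_+$ and $(\delta-c)_+$ are
orthogonal, and $(c-\delta/2)_++(\delta-c)_+$ is invertible. Therefore
\[
k[1]+x\le nx'+m[1]+z+x\le nx+m[1]+z\le k[1].
\]
So for each $\eta\in(0,1)$ there are $r_1\in M_k(\widetilde A)$ and
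$r_2\in M_{k,1}(\widetilde A)$ such that $r:=(r_1,r_2)$ satisfies
$\|r^*r-1_k\oplus a_0\|<\eta$. Then $r_1$ is left invertible, hence invertible
by stable finiteness, and $\|r_1^{-1}\|\le(1-\eta)^{-1/2}$. From
$\|r_1^*r_2\|<\eta$ we get $\|r_2\|\le\eta(1-\eta)^{-1/2}$. Letting $\eta\to0$
gives $a_0=0$, a contradiction.

By Remark~\ref{R:traces}(i) there is now an additive, $\preceq$-monotone map
$d\colon W\to[0,\infty)$ with $d(x)=1$. Extend it by $\infty$ to $\Cu(I)$. By
Remark~\ref{R:traces}(ii),
\[
\tau(b):=\int_0^\infty d\bigl([(b-t)_+]\bigr)\,dt
\]
is additive, tracial and lower semi-continuous on $(I\otimes\K)_+$. It is finite
on all elements $(b-t)_+$ with $t>0$, and $\tau(a)\ge\delta$. So $\tau$ is a
non-zero trace on $I$.

\emph{$\tau$ is balanced.}
Let $u\in M_n(\widetilde A/I)$ be a unitary, and lift it to a contraction
$v\in M_n(\widetilde A)$. Put $b:=v^*v$ and $b'':=vv^*$. For $0<r<r'<1$ the
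classes $[(r-b)_+]$ and $[(r'-b'')_+]$ lie in $W$, because $1-b$ and $1-b''$
belong to $M_n(I)$. We have
\begin{gather*}
[(r-b)_+]+[(b-r)_+]\le n[1],\qquad [(b-r)_+]=[(b''-r)_+],\\
n[1]\le[(b''-r)_+]+[(r'-b'')_+].
\end{gather*}
Together these give $[(r-b)_+]+n[1]\le[(r'-b'')_+]+n[1]$. Thus
$d([(r-b)_+])\le d([(r'-b'')_+])$ whenever $r<r'$. The same holds with $b$ and
$b''$ interchanged. So the two increasing functions $r\mapsto d([(r-b)_+])$ and
$r\mapsto d([(r-b'')_+])$ agree almost everywhere. Integration over $(0,1/2)$
gives
\[
\tau\bigl((\tfrac12-b)_+\bigr)=\tau\bigl((\tfrac12-b'')_+\bigr).
\]
Let $g(t):=\min(\sqrt2,t^{-1/2})$. The contraction $v_0:=vg(b)$ also lifts $u$,
and
\[
1-v_0^*v_0=2(\tfrac12-b)_+,\qquad 1-v_0v_0^*=2(\tfrac12-b'')_+ .
\]
Hence $\tau_*(\partial[u])=0$ by Remark~\ref{R:traces}(iv).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:none}]
Suppose that $\tau$ is a non-zero balanced trace on $I:=I_{F,\eps}$. By
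Proposition~\ref{P:ideal}(ii) we can choose $a_0$ as in \eqref{E:full}. Put
$D:=\overline{a_0Ia_0}$. The restriction of $\tau$ to $D$ is bounded, because
$a_0$ has a local unit of finite trace. It is non-zero, because $D$ is full. We
may assume that it is a state. By Remark~\ref{R:traces}(iii) there is a
$*$-homomorphism $\theta\colon D\to R$ with $\tau_R\circ\theta=\tau|D$.

The left ideal $\overline{Ia_0}$ is a Hilbert $D$-module whose algebra of
compact operators is $I$. Consider the countably generated Hilbert $R$-module
\[
E:=\overline{Ia_0}\otimes_\theta R
\]
and the $*$-homomorphism $\pi\colon A\to\cL(E)$ given by left multiplication.
Then $\pi(I)\subset\K(E)$. Let $\Tr$ be the trace on $\K(E)$ induced by
$\tau_R$. For $y\in\overline{Ia_0}$,
\[
\Tr(\pi(yy^*))=\tau_R(\theta(y^*y))=\tau(yy^*).
\]
Every $(b-t)_+$ with $b\in I_+$ and $t>0$ is a finite sum of such elements
$yy^*$, since $a_0$ is full. So $\Tr\circ\pi=\tau$ on $I$. In particular
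$\pi(I)\ne0$.

Let $\beta\colon A/I\to\cL(E)/\K(E)$ be induced by $\pi$. By naturality its
index map $K_1(A/I)\to K_0(R)=\R$ is $\tau_*\circ\partial$, which is zero. Also
$K_1(R)=0$. Let $\sigma$ be an ample representation of $A/I$, regarded as a
representation of $A$. By Lemma~\ref{L:ext} there is a unitary
$U\colon E\oplus\cH_R\to\cH_R$ such that the $*$-homomorphism
$\Psi:=U(\pi\oplus\sigma)U^*$ satisfies
\[
\Psi(b)-\sigma(b)\in\K\otimes R\qquad(b\in A).
\]
We have $\sigma\in\cC$ by Proposition~\ref{P:ideal}(i), and $\dft(\Psi)=0$. So
$\Psi\in\cC$ by Lemma~\ref{L:glue}. By definition of $I$ this forces
$\Psi(I)=0$, which contradicts $\pi(I)\ne0$.
\end{proof}

\section{From the hyperfinite factor to matrices}\label{S:matrices}

\begin{PRP}\label{P:matrices}
Let $A$ be a separable nuclear \Cast-algebra that satisfies the UCT. Let
$F_1\subset F_2\subset\cdots$ be finite self-adjoint sets of contractions whose
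union has dense linear span in $A$. If $I_{F_k,1/k}=0$ for all $k$, then $A$ is
quasidiagonal.
\end{PRP}

Let $\cQ$ be the universal UHF algebra, realized as a weakly dense subalgebra
of $R$. Let $\Tr$ be the trace on $\K\otimes R$ with $\Tr(e_{11}\otimes1)=1$.
We use the algebra
\[
\Omega:=\ell_\infty(\K\otimes\cQ)/c_0(\K\otimes\cQ),
\]
which contains $\K\otimes\cQ$ as the constant sequences. Put
\[
w_j:=e_{j1}\otimes1,\qquad p:=w_1,\qquad
B:=p\Omega p\cong\ell_\infty(\cQ)/c_0(\cQ),
\]
and let $J$ be the ideal of $\Omega$ generated by $p$. Then $\Omega p$ is a
Hilbert $B$-module with $\K(\Omega p)=J$. More generally, for a closed submodule
$E\subset\Omega p$ we identify $\K(E)$ with the closed linear span of $EE^*$ in
$J$.

\begin{LEM}\label{L:KB}
$K_1(B)=0$, the group $K_0(B)$ is divisible, and the map
$K_0(B)\cong K_0(J)\to K_0(\Omega)$ is injective.
\end{LEM}

\begin{proof}
Unitaries and projections over $B$ lift to sequences of unitaries and
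projections. Every unitary in $M_n(\cQ)$ is joined to $1$ by a path of length at
most $4$, so $K_1(B)=0$. Projections in $\K\otimes\cQ$ are classified by their
traces. Thus $K_0(B)$ is the group of bounded rational sequences modulo the
sequences that are eventually zero. The algebra $\Omega$ has an approximate unit
of projections. So taking traces also maps $K_0(\Omega)$ to the group of all
rational sequences modulo the same subgroup. This map is injective on $K_0(B)$.
\end{proof}

\begin{LEM}\label{L:psi}
Under the assumptions of Proposition~\ref{P:matrices}, let
$\sigma=(\sigma_{ij})$ be an ample representation of $A$ on $\ell_2$. There is a
c.p.c.\ map $\psi\colon A\to\Omega$ such that, for all $a,b\in A$ and all $j$,
\begin{enumerate}
\item $\psi(a)w_j=\sum_i w_i\,\sigma_{ij}(a)$,
\item $\psi(ab)-\psi(a)\psi(b)\in J$.
\end{enumerate}
\end{LEM}

\begin{proof}
By Proposition~\ref{P:ideal}(i), $\sigma\in\cC(F_k,1/k)$ for all $k$. So there
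are c.p.c.\ maps $\varphi_k\colon A\to\K\otimes R$ that converge strictly to
$\sigma$ and satisfy $\|\Delta_{\varphi_k}(a)\|<2/k$ for $a\in F_k$. After
compressing by large finite rank projections of $\K$ we may assume that
$\varphi_k$ has values in $M_{N_k}\otimes R$.

Write $\cQ$ as the closure of an increasing union of matrix algebras $Q_m$. Let
$P_m\colon\K\otimes R\to\K\otimes Q_m$ be the trace preserving conditional
expectation. For $x\in M_{N_k}\otimes R$ the positive element
$P_m(x^*x)-P_m(x)^*P_m(x)$ has trace $\|x-P_m(x)\|_2^2$, which tends to zero.
Choose $m=m_k$ such that this trace is less than $1/k$ for all
$x\in\varphi_k(F_k)$. Put $\psi_k:=P_{m_k}\circ\varphi_k$, and let
$\psi\colon A\to\Omega$ be defined by the sequence $(\psi_k)$.

\Ad{(i)} The maps $P_m$ are contractive $\K$-bimodule maps that fix
$\K\otimes1$. So
\[
\|(\psi_k(a)-\sigma(a))w_j\|\le\|(\varphi_k(a)-\sigma(a))w_j\|\to0 .
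\]

\Ad{(ii)} Let $a\in F_l$. For $k\ge l$,
\[
\Delta_{\psi_k}(a)=P_{m_k}(\Delta_{\varphi_k}(a))+y_k ,
\]
where $y_k\in M_{N_k}\otimes Q_{m_k}$ is a positive contraction with
$\Tr(y_k)<1/k$. The spectral projection $q_k$ of $y_k$ for $(1/k,\infty)$ has
trace less than $1$. So it is equivalent in $\K\otimes\cQ$ to a subprojection of
$p$. Hence $(q_k)$ defines a projection $q\in J$, and
$\Delta_\psi(a)=\Delta_\psi(a)q\in J$. By Remark~\ref{R:maps}(i), the
composition of $\psi$ with $\Omega\to\Omega/J$ is multiplicative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:matrices}]
Let $\sigma$ and $\psi$ be as in Lemma~\ref{L:psi}. Let $T\subset\Omega$ be the
\Cast-algebra generated by $\psi(A)$. Let $T_0\subset J$ be the ideal of $T$
generated by the elements $\psi(ab)-\psi(a)\psi(b)$. We consider two
$T$-invariant submodules of $\Omega p$, namely
\[
E_0:=\overline{T_0\Omega p}\qquad\text{and}\qquad
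E_1:=\overline{\textstyle\sum_j w_jB}\cong\cH_B .
\]
Since $T_0$ is separable, $\K(E_0)=\overline{T_0JT_0}$ is $\sigma$-unital. So
$E_0$ is countably generated, and $T_0\subset\K(E_0)$. By Lemma~\ref{L:psi}(i),
$\psi$ acts on $E_1$ as the $*$-homomorphism $\sigma\otimes1$. Therefore
$T_0E_1=0$, and $E_0$ is orthogonal to $E_1$. Put
$E:=E_0\oplus E_1\subset\Omega p$.

The action of $\psi$ on $E_0$ defines a $*$-homomorphism
$\beta\colon A\to\cL(E_0)/\K(E_0)$. It factors through
$(T+\K(E_0))/\K(E_0)$, and $T+\K(E_0)$ is a \Cast-subalgebra of $\Omega$. By
exactness of the six-term sequence, the index of $\beta$ takes values in the
kernel of $K_0(\K(E_0))\to K_0(\Omega)$. By Lemma~\ref{L:KB} the index map
$K_1(A)\to K_0(B)$ is therefore zero.

Now Lemma~\ref{L:ext} gives a unitary $U\colon E\to\cH_B$ such that the
injective $*$-homomorphism $\lambda:=U^*(\sigma\otimes1)U$ satisfies
\[
c(a):=\lambda(a)-\psi(a)|_E\in\K(E)\qquad(a\in A).
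\]
Regard $c(a)$ as an element of $\Omega$, and put $\psi':=\psi+c$. This map is
linear and self-adjoint. The element $\psi'(ab)-\psi'(a)\psi'(b)$ lies in
$\K(E)$, because $T_0\subset\K(E)$ and $T$ multiplies $\K(E)$ into itself. It
acts as zero on $E$, because $\psi'$ acts there as $\lambda$. Hence it is zero.
So $\psi'\colon A\to\Omega$ is a $*$-homomorphism, and it is injective because
$\lambda$ is.

By the Choi--Effros theorem $\psi'$ lifts to a sequence of c.p.c.\ maps
$\psi'_k\colon A\to\K\otimes\cQ$. These are asymptotically multiplicative, and
$\limsup_k\|\psi'_k(a)\|=\|a\|$. Given a finite subset of $A$, take a direct sum
of finitely many $\psi'_k$ with large $k$, and compose it with a conditional
expectation onto a large finite-dimensional subalgebra. The resulting map is
almost multiplicative and almost isometric on the given set. Thus $A$ is
quasidiagonal.
\end{proof}

\section{Proofs of the main results}

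\begin{proof}[Proof of Theorem \ref{T:main}]
The implication (i)$\Rightarrow$(ii) is standard \cite[sec.~7.1]{BO}, and
(ii)$\Rightarrow$(iii) is Proposition~\ref{P:exist}.

Assume (iii). Every ideal $I_{F,\eps}$ is compact by
Proposition~\ref{P:ideal}(ii), so $A/I_{F,\eps}$ satisfies the UCT. By
Proposition~\ref{P:none}, $I_{F,\eps}$ has no non-zero balanced trace. Hence
$I_{F,\eps}=0$ by (iii). Since $A$ itself satisfies the UCT,
Proposition~\ref{P:matrices} gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Quotients of the algebras in (i) are of the same kind. They are nuclear and
satisfy the UCT \cite{RS}. For (ii), note that nuclearity passes to quotients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:crossed}]
The algebra $A:=B\rtimes\Gamma$ is separable and nuclear. Suppose that it is
stably finite. Let $F$ be a finite self-adjoint set of contractions of the form
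$bu_g$ with $b\in B$ and $g\in\Gamma$. Put $I:=I_{F,\eps}$ and $L:=I\cap B$. The
ideal $L$ is invariant. We claim that $I=L\rtimes\Gamma$.

Let $\delta\colon A\to A\otimes\Cast(\Gamma)$ be the dual coaction,
$\delta(bu_g)=bu_g\otimes u_g$. By Remark~\ref{R:traces}(iii) there is a unital
$*$-homomorphism $\lambda\colon\Cast(\Gamma)\to R$ with $\tau_R(\lambda(u_g))=0$
for $g\ne e$. For a c.p.c.\ map $\varphi\colon A\to\K\otimes R$ put
\[
\varphi^\sharp:=(\varphi\otimes\lambda)\circ\delta\colon
A\to\K\otimes(R\,\overline\otimes\,R)\cong\K\otimes R .
\]
Then $\varphi^\sharp(bu_g)=\varphi(bu_g)\otimes\lambda(u_g)$. Since
$(bu_g)^*(bu_g)\in B$, it follows that
$\Delta_{\varphi^\sharp}(bu_g)=\Delta_\varphi(bu_g)\otimes1$. Thus
$\dft(\varphi^\sharp)=\dft(\varphi)$.

Let $\sigma$ be a representation of $A$ with kernel $I$. Then $\sigma\in\cC$ by
Proposition~\ref{P:ideal}(i). If $\varphi_k\to\sigma$ strictly, then
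$\varphi_k^\sharp$ converges strictly to the $*$-homomorphism
$(\sigma\otimes1\otimes\lambda)\circ\delta$. So this $*$-homomorphism lies in
$\cC$, and hence vanishes on $I$. Let $a\in I$ have Fourier coefficients
$a_g\in B$. Applying the functional $\tau_R(\lambda(u_g)^*\,\cdot\,)$ to the
last tensor factor gives $\sigma(a_gu_g)=0$. Thus $a_g\in L$ for all $g$. Since
$\Gamma$ is amenable, $a\in L\rtimes\Gamma$. This proves the claim.

So $A/I\cong(B/L)\rtimes\Gamma$ satisfies the UCT. Propositions
\ref{P:ideal}(ii), \ref{P:exist} and \ref{P:none} now give $I=0$. The elements
$bu_g$ span a dense subspace of $A$, and $A$ satisfies the UCT. Hence $A$ is
quasidiagonal by Proposition~\ref{P:matrices}. The converse holds for all
\Cast-algebras.

The hypothesis holds in case (i) by Tu's theorem \cite{Tu}. It holds in case
(ii) because the bootstrap class contains the type~I algebras and is closed
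under inductive limits and crossed products by $\Z$ \cite{RS}.
\end{proof}

\section{The role of the UCT}\label{S:UCT}

The UCT was used only in Lemma~\ref{L:ext}. That lemma was applied to the
quotients $A/I_{F,\eps}$ with coefficients in $R$, and to $A$ with coefficients
in $\ell_\infty(\cQ)/c_0(\cQ)$. Propositions \ref{P:ideal} and \ref{P:exist}
hold for every separable nuclear \Cast-algebra. So the topology of $\Prim(A)$
determines how much of the UCT is needed:

\begin{enumerate}
\item[(a)] If $\Prim(A)$ has no non-empty quasi-compact open subset, then none
is needed. Indeed, Section~\ref{S:ideal} remains valid with $\C$ in place of
$R$, and then $I_{F,\eps}=0$ gives quasidiagonality directly. This recovers the
quasidiagonality of such nuclear algebras, which is due to Gabe \cite{Gabe}.
\item[(b)] If $\Prim(A)$ has no quasi-compact open subset other than
$\emptyset$ and itself, then only the UCT for $A$ is needed.
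\end{enumerate}

Two questions are left open. The first is whether the UCT can be dispensed with
altogether; our argument gives nothing new here for simple unital algebras. The
second is whether the stably finite algebras of Theorem~\ref{T:main} embed into
AF algebras, as they do in the cases treated in \cite{Br,Gabe,Pim,Sp}.

\appendix
\section{Preliminaries}

\subsection{Completely positive maps and representations}

\begin{REM}\label{R:maps}
Let $C$ be a separable \Cast-algebra. For the following facts see also
\cite{BO}.
\begin{enumerate}
\item For a c.p.c.\ map $\varphi$ on $C$, the function
$a\mapsto\|\Delta_\varphi(a)\|^{1/2}$ is a seminorm bounded by $\|a\|$, and
\[
\|\varphi(b^*a)-\varphi(b)^*\varphi(a)\|^2
\le\|\Delta_\varphi(a)\|\,\|\Delta_\varphi(b)\|.
\]
So $\varphi$ is multiplicative if $\Delta_\varphi$ vanishes on a set with dense
linear span.
\item (Choi and Effros \cite{CE}.) If $C$ is nuclear, then every c.p.c.\ map
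from $C$ into a quotient of a \Cast-algebra has a c.p.c.\ lift.
\item (Voiculescu \cite{Voi76}.) Call a representation $\sigma$ of $C$
\emph{ample} if its unital extension to $\widetilde C$ sends no non-zero element
to a compact operator. If $\sigma$ is ample and $\rho$ is any representation of
$C$, then $\rho\oplus\sigma$ is a point-norm limit of unitary conjugates of
$\sigma$.
\item (Excision \cite[prop.~2.2]{AAP}.) For a pure state $\omega$ of $C$, a
finite set $G\subset C$ and $\eta>0$, there is $h\in C_+$ with $\|h\|=1$ and
$\|hah-\omega(a)h^2\|<\eta$ for $a\in G$.
\end{enumerate}
\end{REM}

\subsection{Traces}

\begin{REM}\label{R:traces}
\mbox{}
\begin{enumerate}
\item (Goodearl and Handelman \cite{GH}.) Let $W$ be an Abelian monoid with a
translation invariant preorder $\preceq$. Suppose that $x\in W$, and that each
$y\in W$ satisfies $0\preceq y\preceq nx$ for some $n$. If $x+w\preceq w$ holds
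for no $w\in W$, then there is an additive monotone map
$d\colon W\to[0,\infty)$ with $d(x)=1$. This is the existence of a state on the
Grothendieck group of $W$ with order unit $x$.
\item Let $I$ be exact, and let $d\colon\Cu(I)\to[0,\infty]$ be additive and
order preserving with $d(0)=0$. Then
$\tau(b)=\int_0^\infty d([(b-t)_+])\,dt$ is additive, tracial and lower
semi-continuous on $(I\otimes\K)_+$. Indeed, the integral does not change if $d$
is replaced by its lower semi-continuous regularization. It is then a lower
semi-continuous $2$-quasitrace \cite{BH}, \cite[sec.~4]{ERS}. Such quasitraces
are additive on exact algebras by Haagerup's theorem \cite{Haa},
\cite[rem.~2.29(i)]{BlK}.
\item (Connes \cite{Con}.) If $\tau$ is a tracial state on a separable nuclear
\Cast-algebra $D$, then the von Neumann algebra generated by its GNS
representation is hyperfinite. Hence there is a $*$-homomorphism
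$\theta\colon D\to R$ with $\tau_R\circ\theta=\tau$, where $\tau_R$ is the
tracial state of $R$.
\item The homomorphism $\tau_*\colon K_0(I)\to\R$ is natural for trace
preserving $*$-homomorphisms. For $\K\otimes R$ it is an isomorphism. Let $I$ be
an ideal of $A$, and let a contraction $v\in M_n(\widetilde A)$ lift a unitary
$u\in M_n(\widetilde A/I)$. If $1-v^*v$ and $1-vv^*$ lie in the Pedersen ideal
of $M_n(I)$, then
\[
\tau_*(\partial[u])=\tau(1-v^*v)-\tau(1-vv^*).
\]
This follows from the usual formula for $\partial[u]$ in terms of the unitary
dilation of $v$.
\end{enumerate}
\end{REM}

\subsection{Extensions}

A separable \Cast-algebra $C$ \emph{satisfies the UCT} if it is KK-equivalent
to a separable commutative one. Then for every $\sigma$-unital $B$ there is an
exact sequence \cite{RS}
\[
0\to\mathrm{Ext}^1_\Z(K_*(C),K_*(B))\to\mathrm{KK}^1(C,B)
\to\mathrm{Hom}(K_*(C),K_{*+1}(B))\to0 .
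\]
If $C$ is nuclear, then $\mathrm{KK}^1(C,B)$ is the group of unitary equivalence
classes of $*$-homomorphisms $C\to\cL(\cH_B)/\K(\cH_B)$, modulo addition of
those that lift to $*$-homomorphisms. The right-hand map assigns to an extension
its boundary maps \cite[sec.~15, 17.6, 23]{Bla}.

We use two theorems of Kasparov \cite{Kas}. The stabilization theorem says that
$E\oplus\cH_B\cong\cH_B$ for every countably generated Hilbert $B$-module $E$.
The absorption theorem applies to a separable nuclear $C$, an ample
representation $\sigma$ of $C$ and any $*$-homomorphism
$\rho\colon C\to\cL(\cH_B)$. It says that $\rho\oplus(\sigma\otimes1)$ and
$\sigma\otimes1$ are unitarily equivalent modulo compact operators. (Apply
\cite[thm.~6]{Kas} to $\widetilde C$.)

\begin{LEM}\label{L:ext}
Let $C$ be a separable nuclear \Cast-algebra that satisfies the UCT, and let
$\sigma$ be an ample representation of $C$. Let $B$ be a unital \Cast-algebra
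such that $K_0(B)$ is divisible and $K_1(B)=0$. Let $E$ be a countably generated
Hilbert $B$-module, and let $\beta\colon C\to\cL(E)/\K(E)$ be a
$*$-homomorphism whose index map
\[
K_1(C)\to K_0(\K(E))\to K_0(B)
\]
is zero. Then there is a unitary $U\colon E\oplus\cH_B\to\cH_B$ with
$U(\beta\oplus\dot\sigma)U^*=\dot\sigma$, where $\dot\sigma$ denotes
$\sigma\otimes1$ modulo compact operators.
\end{LEM}

\begin{proof}
The map $\beta\oplus0$ on $E\oplus\cH_B\cong\cH_B$ defines a class in
$\mathrm{KK}^1(C,B)$. The left-hand term of the UCT sequence vanishes, because
$K_*(B)$ is divisible. Both boundary maps are zero. So the class is zero, and
there are liftable $t_1,t_2$ with $\beta\oplus0\oplus t_1\sim t_2$, where $\sim$
denotes unitary equivalence. By the absorption theorem,
\[
\beta\oplus\dot\sigma\sim\beta\oplus0\oplus t_1\oplus\dot\sigma
\sim t_2\oplus\dot\sigma\sim\dot\sigma .\qedhere
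\]
\end{proof}

\end{document}
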